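\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm,headheight=14pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\title[Stable embeddings in the Janet dimension]{Stable isometric embeddings of closed manifolds in the Janet dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

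\begin{document}
\begin{abstract}
On every closed manifold of dimension $n\ge1200$, the metrics induced
by smooth embeddings into $\R^{n(n+1)/2}$ contain a set that is
$C^\infty$-open and $C^0$-dense. In any smaller Euclidean space the
induced metrics are nowhere dense in the $C^\infty$ topology. The proof
extends Nash's perturbation theorem, with control of supports, to an
open class of maps for which the embedding system is determined. It
uses no inverse of the linearized operator. At certain singular
characteristics this operator has approximate null vectors concentrated
at a point, and the quadratic interaction of a sparse lattice of them
supplies the $n$ missing components of the metric.
\end{abstract}
\maketitle

\section{Introduction}

Nash's perturbation theorem \cite{Nash56} realizes every metric near
one induced by a free map, and a free map of an $n$-manifold needs at
least $n(n+3)/2$ coordinates. The embedding system has only
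$N=n(n+1)/2$ equations; this is the dimension in the local analytic
theorem of Janet and Cartan \cite{Janet,Cartan}. We show that for large
$n$ stable global embeddings already exist in dimension $N$.

\begin{theorem}\label{thm:main}
Let $M$ be a closed smooth manifold of dimension $n\ge1200$. There is a
set $\mathcal O$ of Riemannian metrics on $M$, open in the $C^\infty$
topology and dense in the $C^0$ topology, such that each
$g\in\mathcal O$ is induced by a smooth embedding
$M\to\R^{n(n+1)/2}$. The $C^\infty$ closure of $\mathcal O$ contains
every metric induced by an embedding into $\R^{n(n+1)/2-864}$.
The dimension is optimal: the metrics induced by smooth maps into
$\R^{n(n+1)/2-1}$ are nowhere dense in the $C^\infty$ topology.
\end{theorem}

Write $\gamma(u)=du\cdot du$ for the metric induced by $u$. The
analytic part of the theorem holds at all \emph{admissible} immersions.
Admissibility is an open condition on $3$-jets, defined at the end of
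this section.

\begin{theorem}\label{thm:perturbation}
Let $M$ be a closed $n$-manifold and $u_0:M\to\R^N$ an admissible
immersion. For each integer $\ell\ge0$ and each $\eta>0$ there are $k$
and $\eps_0>0$ with the following property. For every smooth symmetric
tensor $e$ with $\|e\|_{C^k}<\eps_0$ there is a smooth map $V$,
supported in the $\eta$-neighborhood of $\supp e$, such that
\[
 \gamma(u_0+V)=\gamma(u_0)+e,\qquad \|V\|_{C^\ell}<\eta .
\]
\end{theorem}

Gromov \cite{GromovPDR} and G\"unther \cite{Gunther} embed all metrics
by free maps, the latter in dimension $\max\{N+2n,N+n+5\}$. The lower
bound $N$ is due to Gromov and Rokhlin \cite[Appendix~1]{GR}, and it
has been suggested as the true bound for large $n$; see
\cite[Section~1]{Petrunin}. Gromov conjectured that $\gamma$ is open at
generic maps into $\R^q$ for $q>N$, where the system is
underdetermined. De Leo \cite{DeLeo} proved this, for maps of full
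$2$-rank, when $q\ge N+n-\sqrt{n/2}+1/2$. For $q=N$ the classical
example of global stability is the elliptic Weyl problem on the
two-sphere \cite{Nirenberg}. When $n\ge3$ the system is not elliptic
\cite{BGY}, and the smooth existence theorems known to us are local:
see Bryant, Griffiths and Yang \cite{BGY}, Nakamura and Maeda
\cite{NM}, Long \cite{Long} for all four-dimensional metrics, and Yang
and Wang \cite{YangWang} for $n\ge5$. The local statement fails for
surfaces \cite{OpenAIlocal}.

The arguments of \cite{BGY,NM,Long} invert the linearized system on a
small ball and need a nonsingular characteristic variety. For $n\ge5$
the complex characteristic variety is always singular
\cite[Section~2]{Long}. We make use of its real singular points.

Three earlier ideas enter the proof. Correcting a metric by the mean
square of an oscillation is due to Nash \cite{Nash54}. A smooth
iteration built from free modes, forced modes and adjustments of the
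mean, with accuracy raised in successive blocks, appears in the
construction of surfaces in $\R^4$ in \cite{OpenAI4}, and we follow
that outline. There the system is underdetermined and a free mode can
have any amplitude. For a determined system the amplitude of a simple
characteristic mode is transported along rays and cannot be localized.
We replace such modes by approximate solutions concentrated at a point.
Solutions of this kind go back to H\"ormander \cite{Hormander}, and
oscillator models at symplectic double characteristics are classical
\cite{Boutet}.

Theorem~\ref{thm:main} does not assert that \emph{every} metric on $M$
embeds in $\R^N$, and we have not proved this. The bound $1200$ comes
from a general position argument and has not been optimized.

We now define admissibility. Put
$\xi\odot X=(\xi\otimes X+X\otimes\xi)/2$. For an immersion
$u:M\to\R^N$ let $\II_x\subset\Sym^2T_x^*M$ be the space of second
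fundamental forms at $x$. Its elements are the Hessians of those affine
functions of $u$ that are critical at $x$. Call $u$
\emph{nondegenerate} at $x$ if $\dim\II_x=N-n$. The annihilator
$\cQ_x\subset\Sym^2T_xM$ of $\II_x$ then has dimension $n$. Let
$\pi:\Sym^2T_x^*M\to\cQ_x^*$ be the restriction map. The symbol of the
linearized system is the square matrix
\[
 p(x,\xi):T_x^*M\to\cQ_x^*,\qquad p(x,\xi)X=\pi(\xi\odot X).
\]

Suppose that $p(x,\xi)$ has corank two. Choose a basis $X_1,X_2$ of its
kernel and a basis $\sigma_1,\sigma_2\in\cQ_x$ of the annihilator of
its range, and put $Y_{ab}=\sigma_a(X_b,\cdot)\in T_xM$. Near $(x,\xi)$
the corank-two locus $\Sigma$ is the zero set of a $2\times2$ Schur
complement $(r_{ab})$, with $dr_{ab}=\sigma_a(dp)X_b$ and
$\partial_\xi r_{ab}=Y_{ab}$. If the four vectors $Y_{ab}$ are
independent, each fibre $\Sigma_x$ is a manifold of codimension four
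near this point. The Poisson brackets on $\Sigma$ decompose uniquely as
\begin{equation}\label{eq:omega}
 \omega_{ab,cd}=Y_{ab}\cdot\partial_xr_{cd}-Y_{cd}\cdot\partial_xr_{ab}
 =\alpha_{ac}\epsilon_{bd}+\epsilon_{ac}\beta_{bd},
\end{equation}
where $\alpha,\beta$ are symmetric and $\epsilon$ is the alternating
symbol. Changing the two bases by matrices $G,G'$ replaces $\alpha$ by
$(\det G')\,G\alpha G^T$ and $\beta$ by $(\det G)\,G'\beta G'^T$.
We call $\xi$ a \emph{well} at $x$ if the $Y_{ab}$ are independent,
\begin{equation}\label{eq:well}
 0<\det\beta<\det\alpha,
\end{equation}
and the invariant $\varrho=(\det\beta/\det\alpha)^{1/2}$ has nonzero
differential along $\Sigma_x$.

An immersion is \emph{admissible} at $x$ if it is nondegenerate there
and the classes $\pi(\xi\otimes\xi)$ of its wells generate $\cQ_x^*$ as
a convex cone. Equivalently, no nonzero $\sigma\in\cQ_x$ has
$\sigma(\xi,\xi)\ge0$ at all wells. It is admissible if this holds at
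every point. The condition on the $3$-jet is semialgebraic, and it is
open by the implicit function theorem. It is invariant under
diffeomorphisms of $M$ and invertible affine maps of $\R^N$.

If a one-form $\xi(x)$ has its graph in $\Sigma$, then differentiating
$r_{ab}(x,\xi(x))=0$ gives
\begin{equation}\label{eq:curl}
 \omega_{ab,cd}=-Y_{ab}^iY_{cd}^k(\partial_i\xi_k-\partial_k\xi_i).
\end{equation}

\section{Admissible embeddings}

\begin{theorem}\label{thm:admissible}
Let $M$ be closed of dimension $n\ge1200$, and let
$f:M\to\R^{N-864}$ be a smooth embedding. Then $(f,0)$ is a $C^\infty$
limit of admissible embeddings into $\R^N$.
\end{theorem}

The inequalities \eqref{eq:well} cannot be obtained from general
position alone. We first force $\omega$ to vanish at some covectors, by
means of \eqref{eq:curl}. General position then makes $\omega$ take all
small values nearby.

A \emph{block} consists of four functions
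$\varphi_1,\varphi_2,\psi_1,\psi_2$ and the five \emph{quadratic
coordinates}
\[
 \varphi_a\psi_b\quad(a,b=1,2),\qquad \psi_1^2+\psi_2^2 .
\]
We use a large group of $88$ blocks and a small group of $8$ blocks,
which together have $864$ coordinates.

\begin{lemma}\label{lem:jets}
Let $n\ge1200$. Consider maps into $\R^N$ whose coordinates include one
or both groups, and call all but the quadratic coordinates of these
groups free. Restrict to $3$-jets at a point $x$ such that
\begin{itemize}
\item the coordinates outside the groups form an immersion;
\item within each group the $d\varphi$ and $d\psi$ are independent;
\item there is at most one linear relation among all the $d\varphi$
and $d\psi$.
\end{itemize}
Among these $3$-jets of the free coordinates, the ones that are not
admissible at $x$ have codimension greater than $n$.
\end{lemma}

\begin{proof}
All sets below are semialgebraic, so codimensions can be estimated
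fibre by fibre. Call a set \emph{thin} if its codimension exceeds $n$.
Fix all first jets, and fix the jets of $n$ coordinates outside the
groups that form a chart. By affine invariance we may assume that all
$\varphi$ and $\psi$ vanish at $x$. In the chart, $\II_x$ is spanned by
the Hessians of the other $N-n$ coordinates. The Hessians $B_v$ and the
third derivatives $C_v$ of the remaining free coordinates are
independent variables. The Hessians of the quadratic coordinates are
fixed, and their third derivatives do not involve $C$.

The quadratic coordinates have independent Hessians. This is clear if
the $d\varphi,d\psi$ are independent. Otherwise regard these
differentials as indeterminates, and let $\rho$ be the relation. A
dependence would be a nonzero combination of the quadratic coordinates
that is divisible by $\rho$, and so has rank at most two. Each block
that occurs contributes rank at least two. Thus only one block occurs
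and $\rho$ involves only its variables, contrary to the hypothesis.

Let $W$ be the span of these Hessians. The number of the $B_v$ is $n$
less than the dimension of $\Sym^2T_x^*M/W$, so degeneracy has
codimension $n+1$. On the nondegenerate set, $B\mapsto\cQ_x$ is a
submersion to the Grassmannian of $n$-planes in $W^\perp$. We may
therefore count conditions on $\cQ_x$ using a frame
$(Q_1,\ldots,Q_n)\in(W^\perp)^n$.

Call the large group \emph{principal} if it is present, and the small
group principal otherwise. The principal group has $2e+8$ blocks, where
$e=40$ or $e=0$ bounds the number of other quadratic coordinates. From
now on ``block'' means a block of this group. For block $j$ put
\[
 K_j=\spn(d\varphi^j_1,d\varphi^j_2),\qquad
 H_j=\spn(d\psi^j_1,d\psi^j_2).
\]
Then $p(x,\xi)K_j=0$ for $\xi\in H_j$. Call $\xi\in H_j$ a \emph{seed}
if $p(x,\xi)$ has corank exactly two. At a seed we take
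$X_b=d\varphi_b^j$.

Choose $U\subset T_x^*M$ of dimension $d=384$ containing all the
$d\varphi,d\psi$, and a complement $U'$ of dimension $n'=n-d$. For
$X\in U$ let $G(X)$ be the $n\times n'$ matrix of the restrictions
$Q_i(X,\cdot)|_{U'}$. Since $W\subset\Sym^2U$, the matrices $G(X)$, for
$X$ in a basis of $U$, are unconstrained variables. They are
independent of one another and of $Q|_{U\times U}$.

\smallskip
\emph{Step 1. Outside a thin set, $p(x,d\psi_1^j)$ is injective on
$U/K_j$ for all but at most $2e+2$ blocks.}
Put $\xi_j=d\psi_1^j$. Suppose that $\xi_j\odot Z_j\in\II_x$ with
$Z_j\in U\setminus K_j$ for $2e+3$ blocks. Extend the differentials of
the principal group to a basis of $U$. The vector $Z_j$ involves a
basis element $y\notin K_j$. If $y\ne\xi_j$, let $\lambda_j$ be the
coefficient of the monomial $\xi_jy$. If $y=\xi_j$, let $\lambda_j$ be
the coefficient of $(d\psi_1^j)^2$ minus that of $(d\psi_2^j)^2$. The
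functional $\lambda_j$ vanishes on the Hessians of the principal
quadratic coordinates. It is nonzero on $\xi_j\odot Z_j$ and on at most
one other $\xi_k\odot Z_k$. A greedy choice gives $e+2$ of these forms
that are independent modulo those Hessians. Two of them are then
independent modulo $W$. For fixed $Z_j,Z_k$ this imposes $2n$ linear
conditions on $Q$, so the codimension is at least $2n-2d>n$.

\smallskip
\emph{Step 2. Outside a thin set, all but at most one of the blocks
that pass Step~1 contain a seed.}
Fix $Q|_{U\times U}$, which decides Step~1, and consider
$p(x,d\psi_1^j+t\,d\psi_2^j)$ on $T_x^*M/K_j$. Its $d-2$ columns from
$U/K_j$ have a maximal minor that is a nonzero polynomial in $t$. Its
other columns form the pencil $G(d\psi^j_1)+tG(d\psi^j_2)$. The pencils
for which the full matrix is never injective lie in a complex algebraic
cone.

Choose $n'$ rows not used by the minor. Consider the pencils that
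vanish on all other rows, and on the chosen rows equal the matrix of
multiplication by $c_0+c_1z+\cdots+c_{n'-1}z^{n'-1}$ in the field
$\C(t)[z]/(z^{n'}-t)$, with $c_i\in\C$. The entries are $c_i$ or
$tc_i$, so these pencils form a linear space of dimension $n'$. Each
nonzero one is invertible over $\C(t)$ on the chosen rows. This space
therefore meets the cone only at zero, and the cone has codimension at
least $n'$. Different blocks involve different variables, and $2n'>n$.

\smallskip
\emph{Step 3. Outside a thin set the following hold.
\begin{enumerate}
\item[(a)] At most one block has a seed whose vectors $Y_{ab}$ are
dependent.
\item[(b)] No nonzero $\sigma\in\cQ_x$ satisfies
$\sigma(\xi,\cdot)\in\spn(Y_{ab})$ at a seed $\xi$ in each of three
blocks.
\end{enumerate}}
For a seed $\xi$ write $\sigma_a=\sum_is_{a,i}Q_i$. The independent row
vectors $s_1,s_2$ are determined by $Q|_{U\times U}$ and $G(\xi)$. The
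restrictions $Y_{ab}|_{U'}=s_aG(X_b)$ are thus four free vectors in
$\R^{n'}$. Their dependence has codimension $n'-3$, and the direction
of $\xi$ has one parameter. Since $2(n'-4)>n$, we obtain (a).

For (b), fix $\sigma=\sum_is_iQ_i$ through its coefficients $s$, and
fix $\xi$. The equation $sG(\xi)=0$ has codimension $n'$. If
$sG(\xi)\ne0$, then the condition that it lie in the span of four free
vectors has codimension at least $n'-4$. Allowing the three directions
and $s$ to vary leaves codimension at least $3(n'-5)-n$. This exceeds
$n$ because $n>1167$.

\smallskip
At least four blocks now contain seeds and have independent $Y_{ab}$ at
every seed. Choose four of them and a seed $\xi_j$ in each.

\smallskip
\emph{Step 4. The map $\omega:\Sigma_x\to\R^6$ vanishes at every seed
in these blocks. Outside a thin set it is a submersion at three of the
four chosen seeds.}
A seed is the value of $d\psi$, where $\psi$ is a constant combination
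of $\psi^j_1,\psi^j_2$. At every nearby point $x'$, the function
$(\psi-\psi(x'))(\varphi^j_b-\varphi^j_b(x'))$ is an affine function of
the map, with Hessian $2\,d\psi\odot d\varphi^j_b$ at $x'$. Hence the
graph of $d\psi$ lies in $\Sigma$, and $\omega=0$ by \eqref{eq:curl}.

Now fix $B$. For $\xi\in\Sigma_x$ near $\xi_j$, choose $X_b$ and
$\sigma_a$ smoothly in $\xi$. Let $w_b$ be the linear combination of
the $N-n$ coordinates whose Hessian at $x$ is $\xi\odot X_b$. At every
point $\cQ$ annihilates $\nabla^2w_b$. Differentiating this identity
gives $\partial_ir_{ab}=-\langle\sigma_a,\partial_i\nabla^2w_b\rangle$.
Therefore
\begin{equation}\label{eq:third}
 \omega_{ab,cd}=\langle\sigma_aY_{cd},\nabla^3w_b\rangle
               -\langle\sigma_cY_{ab},\nabla^3w_d\rangle ,
\end{equation}
where the products are taken in $\Sym^3T_xM$.

The eight cubics $\sigma_cY_{ab}$ are independent. Indeed, suppose that
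$\sigma_1Y+\sigma_2Y'=0$ with $Y,Y'\in\spn(Y_{ab})$ not both zero. The
independence of $\sigma_1,\sigma_2$ forces that of $Y,Y'$. Unique
factorization then gives $\sigma_1=Y''Y'$ and $\sigma_2=-Y''Y$ for some
vector $Y''$. All four $Y_{ab}$ would lie in $\spn(Y,Y',Y'')$, which is
impossible. Consequently \eqref{eq:third} at $\xi_j$ defines a
surjective linear map $\Omega_j$ from pairs of cubic forms to $\R^6$.

At $\xi_j$ the function $w_b$ involves only quadratic coordinates. For
$\zeta\in T_{\xi_j}\Sigma_x$, let $\dot w_b(\zeta)$ be the derivative
along $\zeta$ of its coefficients on the free coordinates. Then
\[
 d\omega(\zeta)=\Omega_j\bigl(\dot w_1(\zeta)\cdot C,\
 \dot w_2(\zeta)\cdot C\bigr)+\text{a term independent of }C,
\]
and $\dot w_b(\zeta)\cdot B\equiv\zeta\odot X_b+\xi_j\odot\dot X_b$
modulo $W$. In each of the four tangent spaces choose $n'-4$ vectors
$\zeta$ that are independent modulo $U$. Modulo $\Sym^2U$ the last
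forms lie in $U\otimes(T_x^*M/U)$. The covectors $d\varphi^j_b$ and
$\xi_j$ of the four blocks are independent. Taking components along the
$d\varphi^j_b$ shows that all these forms are independent modulo $W$.
So all the vectors $\dot w_b(\zeta)$ are independent. As $C$ varies,
the four $6\times(n'-4)$ matrices $(d\omega(\zeta))$ are therefore
arbitrary. For each of them, rank less than six has codimension $n'-9$,
and $2(n'-9)>n$.

\smallskip
\emph{Step 5. The remaining jets are admissible.}
Consider the three blocks from Step~4. The condition that
$\xi\in H_j$ be a seed at which $\omega$ is a submersion is Zariski
open. It therefore fails in only finitely many directions. Choose
$\xi,\xi'\in H_j$ that satisfy it and arise from
$d\psi^j_1,d\psi^j_2$ by a rotation. Then
$\xi\otimes\xi+\xi'\otimes\xi'\in\II_x$.

The open set \eqref{eq:well} in $\R^6$ is invariant under all nonzero
real scalings, and $d\varrho\ne0$ on it. Take a curve in $\Sigma_x$
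through $\xi$ whose velocity $\zeta$ has $d\omega(\zeta)$ in this set.
Near $\xi$, and on both sides of it, the curve consists of wells. The
same holds at $\xi'$.

Suppose that $\sigma\in\cQ_x$ is nonnegative at all wells. Then
$\sigma(\xi,\xi)$ and $\sigma(\xi',\xi')$ are nonnegative with sum
zero, so both vanish. Along each curve above $\sigma$ has a minimum at
$\xi$, and hence $\sigma(\xi,\zeta)=0$. The velocities $\zeta$ form an
open subset of $T_\xi\Sigma_x$, which is the annihilator of the
$Y_{ab}$. Thus $\sigma(\xi,\cdot)\in\spn(Y_{ab})$ in three blocks, and
$\sigma=0$ by Step~3(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:admissible}]
Let $\Phi:M\to\R^{384}$ be a generic choice of the functions
$\varphi,\psi$ of both groups. Corank two for $d\Phi$ has codimension
$2(n-382)>n$, so there is at most one relation among the differentials
at each point. In particular, the closed sets on which the
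differentials of the first or of the second group are dependent are
disjoint. Choose smooth functions $\theta_1,\theta_2\ge0$ with disjoint
supports, positive on the respective sets and flat at all their zeros.
These properties persist under $C^1$-small changes of $\Phi$.

Replace each quadratic coordinate $z$ of group $i$ by $z+\theta_iv_z$,
with a new function $v_z$. Let $w:M\to\R^{864}$ be the resulting map.
Where $\theta_i>0$, the jets of these coordinates are unconstrained.
Where $\theta_i=0$, they are the jets of the original quadratic
coordinates, and the differentials of group $i$ are independent. At
each point some $\theta_i$ vanishes. Apply Lemma~\ref{lem:jets} in the
three possible cases. Thom's transversality theorem gives an
arbitrarily small perturbation of $(f,\Phi,v)$ for which $(f,w)$ is
admissible. By affine invariance, $(f,tw)$ is an admissible embedding
for every $t\ne0$. Let $t\to0$.
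\end{proof}

\section{The model operator at a well}

Write $D=-i\partial_y$, and let $\mathcal S$ be the Schwartz space
$\mathcal S(\R^n;\C^2)$.

\begin{lemma}\label{lem:model}
Let $Y_{ab}\in\R^n$ and a real matrix $A$ depend smoothly on a
parameter. Suppose that
$\omega_{ab,cd}=-Y_{ab}^iY_{cd}^k(A_{ik}-A_{ki})$ satisfies
\eqref{eq:well}, and that $\varrho$ is a constant irrational algebraic
number. Near each parameter value, and for all $m\in\Z\setminus\{0\}$,
the matrix operator
\[
 Z^{(m)}=\bigl(Y_{ab}\cdot(D+mAy)\bigr)_{a,b=1,2}:
 \mathcal S\to\mathcal S
\]
has a continuous right inverse and a nonzero null vector, both smooth
in the parameter.
\end{lemma}

\begin{proof}
Dilation and complex conjugation reduce the statement to $m=1$. The
entries of $Z=Z^{(1)}$ are symmetric operators with
$[Z_{ab},Z_{cd}]=-i\omega_{ab,cd}$. The forms $\alpha$ and $\beta$ are
definite, and reflections of the two bases change their signs
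separately. After a smooth real change of the bases we thus have
\[
 [Z_{ab},Z_{cd}]=i(\delta_{ac}\epsilon_{bd}
                  +\varrho\,\epsilon_{ac}\delta_{bd}).
\]
Put
\[
 2Z'=Z_{11}+Z_{22}+i(Z_{21}-Z_{12}),\qquad
 2Z''=Z_{11}-Z_{22}+i(Z_{21}+Z_{12}).
\]
Then $[Z',Z'^*]=\varrho-1$ and $[Z'',Z''^*]=1+\varrho$, while $Z'$
commutes with $Z''$ and $Z''^*$. Complete the linear symbols of these
operators to a symplectic basis, smoothly in the parameter. The
corresponding metaplectic operators act smoothly on $\mathcal S$
\cite[Chapter~4]{Folland}. They transform $Z''$ and $Z'$ into
$c_1\mathfrak a_1$ and $c_2\mathfrak a_2^*$. Here $c_1^2=1+\varrho$,
$c_2^2=1-\varrho$, and $\mathfrak a_1,\mathfrak a_2$ are the
annihilation operators in $y_1,y_2$. In the components $X_1\pm iX_2$ of
the source and the target, $Z$ becomes the fixed operator
\[
 \begin{pmatrix}c_2\mathfrak a_2^*&c_1\mathfrak a_1\\
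 c_1\mathfrak a_1^*&c_2\mathfrak a_2\end{pmatrix}.
\]

Let $H_{j,k}$ be the Hermite functions of $(y_1,y_2)$. The vector
$(0,H_{0,0})$, multiplied by any Schwartz function of the other
variables, is a null vector. For $j,k\ge1$ the operator maps the span
of $(H_{j-1,k-1},0)$ and $(0,H_{j,k})$ to the span of $(H_{j-1,k},0)$
and $(0,H_{j,k-1})$ by the matrix
\[
 \begin{pmatrix}c_2\sqrt k&c_1\sqrt j\\
 c_1\sqrt j&c_2\sqrt k\end{pmatrix}.
\]
If exactly one of $j,k$ is zero, omit the vectors with a negative
index. What remains is a nonzero $1\times1$ block. These blocks exhaust
the target basis. By Liouville's theorem the determinants
$(1-\varrho)k-(1+\varrho)j$ are bounded below in absolute value by a
negative power of $j+k$. Blockwise inversion therefore preserves rapid
decrease of the Hermite coefficients and is continuous on $\mathcal S$.
\end{proof}

\section{A lattice of wave packets}

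Fix an admissible immersion $u_0$. Below, $\mu$ is a large parameter.
Implicit constants and thresholds for $\mu$ may depend on $u_0$, on the
exponent $S$, and on the constants in the hypotheses. Constants may
also depend on the order of differentiation. Neither depends on $\mu$
or on the cube.

\begin{proposition}\label{prop:cube}
There are $\delta>0$ and finitely many charts, with compact subsets
whose interiors cover $M$, such that the following holds for every $S$
and all large $\mu$. Let $Q$ be a coordinate cube of side $3/\mu$ that
meets one of the compact subsets. Let $\mu^3\le\Theta\le\mu^S$ and
$h=\Theta^{-10}$. Suppose that a map $u$, a symmetric tensor $e$ and a
positive function $T$ satisfy $\|u-u_0\|_{C^4}\le\delta$, $|e|\le\delta$
and, for all $l\ge0$,
\[
 \|u\|_{C^{4+l}}+\|e\|_{C^l}\lesssim\Theta^l,\qquad
 |\nabla^lT|\lesssim T\Theta^l,\qquad
 \mu^{-S}\lesssim T\le h^{10}
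\]
on $Q$. Then there is a smooth map $V:Q\to\R^N$ with
\[
 |\nabla^lV|\lesssim Th^{-2l}\quad(l\ge0),\qquad
 |\gamma(u+V)-\gamma(u)-T^2e|\lesssim\mu^{-S}.
\]
\end{proposition}

The proof occupies this section.

\subsection{Local data}
Wells with irrational algebraic $\varrho$ are dense among the wells at
a point $x_0$. Choose finitely many of them, $\xi_1,\ldots,\xi_J$,
whose classes $\pi(\xi_j\otimes\xi_j)$ generate $\cQ_{x_0}^*$ as a
cone. These classes satisfy a linear relation with strictly positive
coefficients. Apply the implicit function theorem to
$(r_{ab},\varrho)$ in the variable $\xi$. For $x$ near $x_0$ and $u$
near $u_0$, it extends each $\xi_j$ to a well $\xi_j(x)$ with constant
$\varrho$, depending smoothly on $x$ and the $3$-jet of $u$. For small
$e$ we can write
\begin{equation}\label{eq:positive}
 \pi e=\sum_jc_j\,\pi(\xi_j\otimes\xi_j),\qquad c_j\ge c>0,
\end{equation}
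with $c_j$ smooth in $x$, the $3$-jet and $e$. By \eqref{eq:curl},
Lemma~\ref{lem:model} applies to $\xi_j$ with
$A_{ik}=\partial_i(\xi_j)_k$. The parameter is $x$ together with the
$4$-jet of $u$.

At a well, $\det(r_{ab})$ has a nonzero quadratic part in $\xi$. Hence
$\det p(x,\cdot)$ is a nonzero polynomial, and its norm is bounded
below near $x_0$. Compactness of $M$ now gives the charts and $\delta$.
Each $x$-derivative of the objects just chosen costs at most a factor
$\Theta$.

Let $\cL$ be the linearization of $\gamma$ at $u$, so that
$\gamma(u+V)=\gamma(u)+\cL V+\gamma(V)$. If $X=V\cdot du$, then
$\cL V=2\sym\nabla X-2V^\perp\cdot\II$, where $\nabla$ is the
Levi-Civita connection of $\gamma(u)$. Put
\[
 PX=\pi(\sym\nabla X)=p(x,\partial)X+\text{terms of order zero},
\]
and choose a smooth right inverse $\iota$ of $\pi$. Given a one-form
$X$ and a symmetric tensor $F$, nondegeneracy defines a unique
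$V=\mathcal V(X,F)$ with
\[
 V\cdot du=X,\qquad
 V^\perp\cdot\II=(1-\iota\pi)(\sym\nabla X-F/2).
\]
It satisfies
\begin{equation}\label{eq:reduction}
 \cL\,\mathcal V(X,F)=F+\iota(2PX-\pi F).
\end{equation}

\subsection{The lattice}
Put $L=\mu^{1/(6n^2)}$ and $\Lambda=L\,R\Z^n$ for a rotation $R$. The
dual lattice is $\Lambda^*=2\pi L^{-1}R\Z^n$. We can choose $R$ so that
\begin{equation}\label{eq:elliptic}
 |\det p(x,k/|k|)|\gtrsim L^{-2n^2-n}
 \qquad(x\in Q,\ k\in\Lambda^*,\ 0<|k|\le L).
\end{equation}
Indeed, at the centre of $Q$, the unit covectors with $|\det p|\le s$
have measure $O(s^{1/n})$, by the Remez inequality for polynomials of
degree $n$ \cite{BG}. There are $O(L^{2n})$ vectors $k$. For
$s=L^{-2n^2-n}$ the excluded rotations thus have measure $O(L^{-1})$.
Across $Q$ the symbol changes by $O(1/\mu)=o(s)$.

Put $k_j=(j/J)L\,Re_1$. The points of the cosets $k_j+\Lambda$,
$1\le j\le J$, are at mutual distance at least $L/J$. Note also that
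$L^n\le\Theta$.

\subsection{Profiles}
A \emph{profile} $F$ consists of smooth functions of
$(x,y)\in Q\times\R^n$. There is one function $F_0$ that is
$\Lambda$-periodic in $y$. There are also boundedly many functions
$F_{j,m}$, with $1\le j\le J$ and $m\in\Z\setminus\{0\}$, that are
Schwartz in $y$. The profile represents
\[
 F^\sharp(x)=F_0(x,x/h)+\sum_{j,m}\ \sum_{k\in k_j+\Lambda}
 F_{j,m}(x,y)\,e^{im\xi_j(x)\cdot y/h}\Big|_{y=x/h-k}.
\]
It is \emph{real} if $F_0$ is real and $F_{j,-m}=\overline{F_{j,m}}$.
Its \emph{mean} $\langle F\rangle(x)$ is the average of $F_0(x,\cdot)$.
Functions of $x$ alone are profiles. For a function $0<w(x)\lesssim1$,
write $F=O(w)$ if
\[
 |\nabla_x^l\nabla_y^{l'}F_0|
 +(1+|y|)^{l''}|\nabla_x^l\nabla_y^{l'}F_{j,m}|
 \lesssim w(x)\,\Theta^{2l}
 \qquad\text{for all }l,l',l''.
\]
In this case $|\nabla^lF^\sharp|\lesssim wh^{-2l}$.

Differentiation acts exactly on profiles. On $F_0$ and on $F_{j,m}$,
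respectively, $\partial_i$ acts as
\begin{equation}\label{eq:derivative}
 h^{-1}\partial_{y_i}+\partial_{x_i},\qquad
 h^{-2}\,\mathrm im(\xi_j)_i
 +h^{-1}\mathrm i(D+mAy)_i+\partial_{x_i},
\end{equation}
where $\mathrm i=\sqrt{-1}$. It maps $O(w)$ to $O(h^{-2}w)$. Thus
$\cL$, $P$ and $\mathcal V$ act on profiles and commute with $\sharp$.

To multiply two profiles, multiply the sums they represent and discard
the products of terms with different centres $k$. Explicitly,
$F_0F_0'$ is periodic. The pair $F_0,F'_{j,m}$ gives the $(j,m)$
component $F_0(x,y+k_j)F'_{j,m}(x,y)$. The product $F_{j,m}F'_{j,m'}$
is a $(j,m+m')$ component if $m+m'\ne0$. If $m+m'=0$, it gives the
periodic function
\[
 \sum_{k\in k_j+\Lambda}(F_{j,m}F'_{j,-m})(x,y-k),
 \qquad\text{with mean}\quad
 L^{-n}\int_{\R^n}F_{j,m}F'_{j,-m}\,dy.
\]
We have $O(w)O(w')\subset O(ww')$. By the separation of the centres,
the discarded terms are smaller than every power of $L^{-1}$, and hence
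of $\mu^{-1}$. Put $\Gamma(V,V')=\sym(\partial V\cdot\partial V')$,
computed with this product.

\subsection{Forced and free modes}

\begin{lemma}\label{lem:forced}
For every $S'$ and every real tensor profile $F=O(w)$, there is a real
profile $V=O(h^{-2}w)$ with
\[
 \cL V=F-\iota\langle\pi F\rangle+O(\mu^{-S'}w).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:reduction} it is enough to solve $PX=f+O(\mu^{-S'}w)$ with
$X=O(w)$, when $f=O(w)$ has mean zero. We treat the components
separately. Write $P_x$ for $P$ acting in $x$ with $y$ fixed. It maps
$O(w)$ to $O(\Theta^2w)$.

On the periodic component, $P=h^{-1}p(x,\partial_y)+P_x$. The Fourier
coefficients $f_k(x)$ decrease rapidly in $|k|$. So the modes with
$|k|>L$ are $O(\mu^{-S'}w)$ for every $S'$. Put
\[
 X=h\sum_{0<|k|\le L}p(x,\mathrm ik)^{-1}f_k(x)e^{\mathrm ik\cdot y}.
\]
By \eqref{eq:elliptic} the inverse matrices are $O(L^{2n^2+n+1})$, and
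each $x$-derivative costs at most $L^{2n^2+n}\Theta\le\Theta^2$.
Summation costs a factor $L^n$. Hence $X=O(h\mu w)$. Apart from the
high modes, the residual is $P_xX=O(\Theta^{-7}w)$, and it has mean
zero. Finitely many repetitions give the required accuracy.

On the $(j,m)$ component, \eqref{eq:derivative} gives
\[
 P=h^{-2}p_0+h^{-1}p_1+P_x,\qquad
 p_0=\mathrm im\,p(x,\xi_j),\qquad p_1=\mathrm i\,p(x,D+mAy).
\]
The matrix $p_0$ has constant corank two. Choose a smooth projection
$\Pi$ whose kernel is the range of $p_0$, and a smooth matrix $E$ with
$p_0E=1-\Pi$. In the bases $X_b$ and $\sigma_a$, the restriction of
$\Pi p_1$ to $\ker p_0$ is $\mathrm iZ^{(m)}$. Lemma~\ref{lem:model}
gives $a=O(w)$, with values in $\ker p_0$, such that
$\Pi p_1a=\Pi f$. Then
\begin{equation}\label{eq:packet-inverse}
 X=ha+h^2E(f-p_1a)\quad\text{satisfies}\quad
 X=O(hw),\quad PX=f+O(h\Theta^2w).
\end{equation}
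Since $h\Theta^2=\Theta^{-8}$, finitely many repetitions again suffice.
We do this for $m>0$ and take conjugates for $m<0$.
\end{proof}

\begin{lemma}\label{lem:free}
Fix $S'$. To real functions $v=(v_1(x),\ldots,v_J(x))=O(w)$ one can
associate a real profile $\cK v=O(w)$ such that
\[
 \cL\cK v=O(\mu^{-S'}w),\qquad \partial\cK v=O(L^{n/2}w).
\]
For a second family $v'=O(w')$,
\begin{equation}\label{eq:mean}
 \langle\Gamma(\cK v,\cK v')\rangle
 =\sum_jv_jv_j'\,\xi_j\otimes\xi_j+O(\Theta^{-7}ww').
\end{equation}
\end{lemma}

\begin{proof}
Work in the $(j,1)$ component. Let $a_j(x,y)\in\ker p_0$ be the null
vector of $\Pi p_1$ from Lemma~\ref{lem:model}. We have
$\xi_j\odot a_j=\nu_j\cdot\II$ for a complex normal vector
$\nu_j(x,y)$, which is nonzero wherever $a_j$ is. Normalize $a_j$ so
that $2\int|\nu_j|^2\,dy=1$ for each $x$.

The profile $v_j(a_j-hEp_1a_j)$ is mapped by $P$ into $O(\Theta^2w)$.
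Correcting it repeatedly by \eqref{eq:packet-inverse} gives
$X=v_ja_j+O(\Theta^{-8}w)$ with $PX=O(\mu^{-S'}w)$. By
\eqref{eq:derivative}, the profile $V=h^4L^{n/2}\mathcal V(X,0)$
satisfies
\[
 V=O(h^2L^{n/2}w),\qquad
 \partial V=-L^{n/2}v_j\,\xi_j\otimes\nu_j+O(L^{n/2}\Theta^{-8}w).
\]
Let $\cK v$ be the sum over $j$ of these components and their
conjugates. Components with different $j$ have different centres. The
formula for the mean of a product now gives \eqref{eq:mean}.
\end{proof}

\subsection{The nonlinear equation}
For a real profile $V$ put
\[
 \mathcal E(V)=T^2e-\cL V-\Gamma(V,V).
\]
We make finitely many corrections. Because $T\gtrsim\mu^{-S}$ and
$\Theta\le\mu^S$, we can fix $S'$ so large that the errors
$O(\mu^{-S'}w)$ in the two lemmas are absorbed in every estimate below.

First we record the effect of a forced correction. Suppose that
$\eta\le1$ and
\begin{equation}\label{eq:before}
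 \partial V=O(L^{n/2}T),\qquad
 \mathcal E(V)=O(L^nT^2\eta),\qquad
 \langle\pi\mathcal E(V)\rangle=O(T^2\eta'),
\end{equation}
where $\eta'\ge\eta\,\Theta^{-7}$. Apply Lemma~\ref{lem:forced} to
$\mathcal E(V)$ and call the result $V'$. Since $T\le h^{10}$, both
$V'$ and $\partial V'$ are $O(h^5T\eta)$. Therefore
\begin{equation}\label{eq:after}
 \mathcal E(V+V')=\iota\langle\pi\mathcal E(V)\rangle
 -2\Gamma(V,V')-\Gamma(V',V')+O(\mu^{-S'})=O(T^2\eta').
\end{equation}

Start with $v^0_j=T\sqrt{c_j}$, using \eqref{eq:positive}. By
\eqref{eq:mean}, the profile $\cK v^0$ satisfies \eqref{eq:before} with
$\eta=1$ and $\eta'=\Theta^{-7}$. After the forced correction we have
\begin{equation}\label{eq:induction}
 V=O(T),\qquad \partial V=\partial\cK v^0+O(T\Theta^{-6}),\qquad
 \mathcal E(V)=O(T^2\eta)
\end{equation}
with $\eta=\Theta^{-7}$.

Assume \eqref{eq:induction} for some $\eta\le\Theta^{-7}$. The classes
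$\pi(\xi_j\otimes\xi_j)$ span, so there is $v=O(T\eta)$ with
\[
 2\sum_jv_j^0v_j\,\pi(\xi_j\otimes\xi_j)
 =\langle\pi\mathcal E(V)\rangle .
\]
Then $\mathcal E(V+\cK v)=O(L^nT^2\eta)$. By \eqref{eq:mean} and
\eqref{eq:induction},
\[
 \langle\pi\mathcal E(V+\cK v)\rangle
 =O\bigl(T^2\eta\,(\Theta^{-7}+L^{n/2}\Theta^{-6}+L^n\eta)\bigr)
 =O(T^2\eta/\Theta).
\]
A forced correction, estimated by \eqref{eq:after}, restores
\eqref{eq:induction} with $\eta/\Theta$ in place of $\eta$. After a
number of steps depending only on $S$ we have $\eta\le\mu^{-S}$. The
map $V^\sharp$ proves Proposition~\ref{prop:cube}.\qed

\section{Iteration with increasing accuracy}

The next statement combines the cubes. Its essential feature is that
the exponent $b$ does not depend on the accuracy $S$.

\begin{proposition}\label{prop:stage}
There is an integer $b$, depending only on $u_0$, such that the
following holds for every $S$ and all large $\mu$. Suppose that
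$\|u-u_0\|_{C^4}\le\delta/2$, $|e|\le\delta$ and
\[
 \|u\|_{C^{4+l}}+\|e\|_{C^l}\lesssim\mu^{3l}\quad(l\ge0),\qquad
 \mu^{-S}\le\eps\le\mu^{-10b}.
\]
Then there is a smooth $V:M\to\R^N$, supported within distance
$O(1/\mu)$ of $\supp e$, with
\[
 \|V\|_{C^l}\lesssim\sqrt\eps\,\mu^{bl}\quad(l\ge0),\qquad
 \|\gamma(u+V)-\gamma(u)-\eps e\|_{C^0}\lesssim\mu^{-S}.
\]
\end{proposition}

\begin{proof}
In each chart take the cubes $Q$ of a grid of side $1/\mu$ that meet
the chosen compact subset. Colour them with a fixed number $I$ of
colours, so that the concentric cubes $3Q$ of one colour are disjoint.
Put $b=3\cdot20^I$.

We need a partition of unity with controlled logarithmic derivatives.
Rescale fixed functions to obtain $0\le\kappa_Q\le1$, equal to zero on
$Q$ and to one outside $2Q$. Obtain in the same way a cutoff
$0\le\zeta_Q\le1$, equal to one on $2Q$ and supported inside $3Q$. On
$3Q$ put
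\[
 w_Q=\mu^{-(S+b)\kappa_Q},\qquad
 \chi_Q=w_Q\Bigl(\sum_{Q'}\zeta_{Q'}^2w_{Q'}^2\Bigr)^{-1/2}.
\]
The sum lies between one and a constant. Hence
$\sum_Q\zeta_Q^2\chi_Q^2=1$ and
\[
 \mu^{-S-b}\lesssim\chi_Q\le1,\qquad
 |\nabla^l\chi_Q|\lesssim(\mu\log\mu)^l\chi_Q .
\]
Moreover $\chi_Q\le\mu^{-S-b}$ outside $2Q$.

Treat the colours $i=0,\ldots,I-1$ in turn, with
$\Theta_i=\mu^{3\cdot20^i}$. Thus $h_i^{-2}=\Theta_{i+1}\le\mu^b$. For
each cube of colour $i$ such that $3Q$ meets $\supp e$, apply
Proposition~\ref{prop:cube} on $3Q$ to the current map. Use
$T=\sqrt\eps\,\chi_Q$ and the exponent $2S+b$. Add $\zeta_QV_Q$ to the
map, where $V_Q$ is the solution.

On $2Q$ the metric changes by $\eps\zeta_Q^2\chi_Q^2e+O(\mu^{-S})$.
This is also true outside $2Q$, because there both
$|d(\zeta_QV_Q)|\lesssim T\mu^b$ and $T^2$ are $O(\mu^{-S})$. The
correction for colour $i$ has $C^l$ norm $O(\sqrt\eps\,\Theta_{i+1}^l)$.
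Since $\sqrt\eps\le\mu^{-5b}$, the new map stays within $\delta$ of
$u_0$ in $C^4$ and satisfies the hypotheses with $\Theta_{i+1}$.
Summing the changes of the metric over the colours proves the
proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perturbation}]
Put $g=\gamma(u_0)+e$. For an integer $s\ge10b+1$ let $k=k(s)=b(s+2)$.
Say that a smooth map $u$ is \emph{in state $(s,\mu)$} if
\[
 \|g-\gamma(u)\|_{C^0}\le\mu^{-s},\qquad
 \|u\|_{C^{k+1}}+\|g\|_{C^k}\le\mu^k,\qquad
 \|u-u_0\|_{C^4}\le\delta/4 .
\]
We describe one step from such a state. Its constants depend on $s$ but
not on $u$ or $g$.

The tensor $F=g-\gamma(u)$ has $\|F\|_{C^k}\lesssim\mu^k$, by the tame
product estimate. Mollify $u$ and $F$ at scale $\mu^{-3}$, using a
compactly supported kernel whose moments of orders $1$ to $k+1$ vanish.
The results $\bar u,\bar F$ satisfy
\[
 \|u-\bar u\|_{C^1}+\|F-\bar F\|_{C^0}\lesssim\mu^{-2k},\qquad
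 \|u-\bar u\|_{C^4}=o(1).
\]
Put $\eps=\mu^{1-s}$. The map $\bar u$ and the tensor $\bar F/\eps$
satisfy the hypotheses of Proposition~\ref{prop:stage} with $S=2k$.
Their derivative bounds use only $\|u\|_{C^4}$ and $\|F\|_{C^0}$. We
obtain $V$ with
\begin{equation}\label{eq:step}
 \|V\|_{C^l}\le C_{s,l}\,\mu^{bl-(s-1)/2}\quad(l\ge0),\qquad
 \|g-\gamma(u+V)\|_{C^0}\lesssim\mu^{-2k}.
\end{equation}
For the second estimate we used that replacing $\bar u$ by $u$ changes
$\gamma(\bar u+V)-\gamma(\bar u)$ by $2\sym(d(u-\bar u)\cdot dV)$.

Put $\mu'=\mu^{2b}$, so that $\mu^{-2k}=\mu'^{-s-2}$. There is a
threshold $\mu_*(s)$ above which the step is defined and has the
following properties.
\begin{enumerate}
\item $\|g-\gamma(u+V)\|_{C^0}\le\mu'^{-s-1}$ and
$\|u+V\|_{C^{k+1}}+\|g\|_{C^k}\le\mu'^k$.
\item $\|V\|_{C^l}\le\mu^{-1}$ whenever $s\ge2bl+5$.
\item $V$ is supported within distance $\mu^{-1/2}$ of $\supp F$.
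\end{enumerate}

Choose $s_0=2b\max\{\ell,5\}+5$ and a large $\mu_0\ge\mu_*(s_0)$, and
put $\mu_{j+1}=\mu_j^{2b}$. If $\|e\|_{C^{k(s_0)}}<\mu_0^{-s_0}$, then
$u_0$ is in state $(s_0,\mu_0)$. Iterate the step, setting
$u_{j+1}=u_j+V_j$. By (2), all iterates stay within
$\sum_j\mu_j^{-1}<\min\{\eta,\delta/4\}$ of $u_0$ in
$C^{\max\{\ell,4\}}$. By (1), the state is reproduced at each step.

We raise $s$ as follows. While $s$ is fixed, \eqref{eq:step} controls
derivatives of every order. For $k'=k(s+1)$ it gives
\[
 \|u_j\|_{C^{k'+1}}+\|g\|_{C^{k'}}
 \le C\mu_{j-1}^{b(k'+1)}=C\mu_j^{(k'+1)/2},
\]
where $C$ may depend on $g$ and on the map at which this value of $s$
was begun, but not on $j$. Together with (1), this shows that after
finitely many steps $u_j$ is in state $(s+1,\mu_j)$ with
$\mu_j\ge\mu_*(s+1)$. We then replace $s$ by $s+1$ and continue.

Thus $s\to\infty$. By (2), the series $V=\sum_jV_j$ converges in every
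$C^l$, and by (1) we have $\gamma(u_0+V)=g$. Finally,
$\supp(g-\gamma(u_{j+1}))\subset\supp(g-\gamma(u_j))\cup\supp V_j$. By
(3), the support of $V$ lies within $\sum_j\mu_j^{-1/2}$ of $\supp e$.
This is less than $\eta$ when $\mu_0$ is large.
\end{proof}

\section{Geometric consequences}

We now prove Theorem~\ref{thm:main}.

\subsection{The open set}
Let $\mathcal O$ be the set of metrics induced by admissible embeddings
$M\to\R^N$. These embeddings form a $C^3$-open set, so $\mathcal O$ is
open by Theorem~\ref{thm:perturbation} with $\ell=3$. By
Theorem~\ref{thm:admissible}, its $C^\infty$ closure contains
$\gamma(f)$ for every embedding $f:M\to\R^{N-864}$.

\subsection{Density}
Any Riemannian metric on $M$ is induced by a $C^1$ embedding into
$\R^{2n+1}$ \cite{Nash54}. Approximate this embedding in $C^1$ by
smooth embeddings. Their metrics converge uniformly to the given one.
They lie in the closure of $\mathcal O$ because $2n+1\le N-864$.

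\subsection{Optimality of the dimension}
We use the classical count of jets \cite[Appendix~1]{GR}. At a fixed
point, the $k$-jet of $\gamma(u)$ is a polynomial function of the
$(k+1)$-jet of $u$. For large $k$,
\[
 (N-1)\binom{n+k+1}{n}<N\binom{n+k}{n}.
\]
The $k$-jets of metrics induced from $\R^{N-1}$ therefore lie in a
proper algebraic subset of the jet space. Taking the $k$-jet at a point
is a continuous open map on the space of smooth metrics. The preimage
of that subset is thus closed and has empty interior.\qed

\section*{Declaration of AI use}
This manuscript was written by an AI system.

\end{document}
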